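\documentclass{amsart}
\usepackage{amssymb,amsthm,enumerate}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Tr}{\operatorname{Tr}}
\newcommand{\SL}{\mathrm{SL}(2,\R)}
\newcommand{\hdim}{\mathbf{dim}_\mathrm{H}}
\newcommand{\bdim}{\mathbf{dim}_\mathrm{B}}
\newcommand{\lhdim}{\mathbf{dim}_\mathrm{H}^\mathrm{loc}}
\newcommand{\lbdim}{\overline{\mathbf{dim}}{}_\mathrm{B}^\mathrm{loc}}
\newcommand{\Capa}{\operatorname{Cap}}

\begin{document}

\title[Monotone dimension for Ising chains]{Fibonacci Ising chains at arbitrary couplings: monotonicity of fractal dimensions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study the energy spectrum of the Fibonacci quantum Ising chain and the Lee-Yang set of the Fibonacci classical Ising chain, for all distinct ferromagnetic couplings. In both cases the box-counting and Hausdorff dimensions agree. In the quantum case the local dimension decreases strictly with the absolute value of the energy, and the global dimension is a strictly unimodal function of the transverse field, equal to one exactly at criticality. In the classical case the dimension decreases strictly with the temperature. The main step is a theorem on Sturmian Schr\"odinger operators: for every irrational frequency, the Hausdorff dimension of the spectrum is a non-increasing function of the coupling constant. For the Fibonacci Hamiltonian it is strictly decreasing.
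\end{abstract}

\maketitle

\section{Introduction}

The trace map turns spectral questions about one-dimensional quasicrystals into questions about a polynomial dynamical system. In the Fibonacci case this system is hyperbolic on the positive level surfaces of its invariant \cite{Cas,DG09,Can}, which has led to a detailed theory of the Fibonacci Hamiltonian \cite{DGY}. Ising chains lead to the same map, but their initial conditions move across the level surfaces, so their spectra are multifractal. In this paper we determine how the dimension varies, both along the spectrum and with the physical parameters.

\subsection{Quantum chains}

Extending \cite{Y14}, Yessen \cite[Theorem 3.5]{Y} showed that the energy spectrum of the Fibonacci quantum Ising chain is a Cantor set whose local dimension is continuous and nowhere locally constant. He proved that its box-counting and Hausdorff dimensions agree when the two couplings are close, and conjectured that closeness is unnecessary. The obstacle is a possible tangency between the curve of initial conditions and the center-stable manifolds of the trace map. Damanik, Gorodetski and Yessen \cite{DGY} excluded tangencies for the Schr\"odinger line, which stays in one level surface. For curves crossing the surfaces, the results known to us \cite{Y13,DMY,MY} allow finitely many tangencies outside perturbative regimes.

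We prove the conjecture, and we replace non-constancy of the local dimension by strict monotonicity. This yields a formula for the global dimension in terms of the excitation gap, and the shape of its dependence on the field.

\subsection{Classical chains}

The Lee-Yang set of the Fibonacci chain was described in \cite[Theorem 3.12]{Y}, again with equality of dimensions for close couplings, and it was related to CMV matrices in \cite{DMY2}. We obtain equality of dimensions for all couplings, and strict monotonicity in the temperature.

\subsection{Dependence on the coupling constant}

Both models are governed by the dimension $D(\lambda)$ of the spectrum of the Fibonacci Hamiltonian at coupling $\lambda$. This function is analytic \cite{Can,Pol}, and its behavior at zero and at infinity is known \cite{DG11,DEGT}; see \cite{DEFGM} for a recent summary. Whether it is monotone is among the open problems in \cite[Section 8]{DEG}, and we know of no earlier solution. We prove monotonicity for all Sturmian frequencies.

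The central new point is that every critical value of the discriminant of a periodic approximant moves away from zero as $\lambda$ grows. The level sets of the discriminant therefore evolve by a Loewner equation, along which Riesz energies are monotone. Several ingredients have older sources. Critical values were used as spectral coordinates by Marchenko and Ostrovskii \cite{MO}. Our energy estimate is a version, adapted to Loewner flows, of Hamilton's theorem \cite{Ham} that conformal self-maps of the disk do not lower the dimension of boundary sets which they send into the boundary. The positivity of transfer matrices in Section \ref{ss:cone} is classical; compare Deift and Simon \cite{DS}.

\section{Sturmian words and monotone families of matrices}

\subsection{Sturmian words and the Fibonacci hull}\label{ss:words}

Let $\alpha=[0;a_1,a_2,\dots]$ be irrational. Put $m_1=a_1-1$ and $m_k=a_k$ for $k\ge2$, and define words by
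\[
\mathbf s_{-1}=1,\qquad \mathbf s_0=0,\qquad \mathbf s_{k+1}=\mathbf s_k^{\,m_{k+1}}\mathbf s_{k-1}.
\]
For $k\ge1$, the word $\mathbf s_k$ is a prefix of the sequence $\chi_{[1-\alpha,1)}(j\alpha \bmod 1)$, $j\geq1$ \cite{BIST}. We write $q_k$ for its length.

The Fibonacci words are $\mathbf f_0=b$, $\mathbf f_1=a$ and $\mathbf f_{n+1}=\mathbf f_n\mathbf f_{n-1}$, with lengths $F_n$. The hull $\Omega\subset\{a,b\}^\Z$ consists of the sequences all of whose finite subwords occur in some $\mathbf f_n$. Let $\phi=(1+\sqrt5)/2$. In a subword of length $k$, the number of letters $a$ differs from $k/\phi$ by less than one \cite[Chapter 2]{Lot}.

\subsection{A cone of traceless matrices}\label{ss:cone}

Let $\mathsf R=\left(\begin{smallmatrix}0&1\\-1&0\end{smallmatrix}\right)$. For a real traceless $2\times2$ matrix $Y$, the matrix $Q(Y)=-\mathsf RY$ is symmetric and has the same determinant as $Y$. Let $\mathcal C$ be the convex cone of those $Y$ for which $Q(Y)$ is positive definite. Since $Q(M^{-1}YM)=M^{T}Q(Y)M$ for $M\in\SL$, this cone is invariant under conjugation, and each $Y\in\mathcal C$ is conjugate to $\sqrt{\det Y}\,\mathsf R$. Minkowski's determinant inequality gives
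\begin{equation}\label{eq:mink}
\sqrt{\det(X+Y)}\ge\sqrt{\det X}+\sqrt{\det Y},\qquad X,Y\in\mathcal C .
\end{equation}
We shall combine these facts with the product rule
\begin{equation}\label{eq:prod}
(MN)^{-1}(MN)'=N^{-1}(M^{-1}M')N+N^{-1}N'.
\end{equation}
For $p>0$ and $v\in\R$, define the transfer matrix
\[
T_{p,v}(t)=\frac1p\begin{pmatrix}t-v&-1\\p^2&0\end{pmatrix}.
\]

\begin{lem}\label{lem:cone}
Let $M\in\SL$.
\begin{enumerate}[i.]
\item If $Y\in\mathcal C$, then $(\Tr MY)^2\ge(4-(\Tr M)^2)\det Y$. If in addition $|\Tr M|\le2$ and $M\ne\pm\mathbb I$, then $\Tr MY\neq0$.
\item If $|\Tr M|>2$, then $\Tr MY=0$ for some $Y\in\mathcal C$.
\item If $M(t)$ is a product of at least two matrices of the form $T_{p,v}(t)$, then $M^{-1}M'\in\mathcal C$ for all real $t$.
\end{enumerate}
\end{lem}

\begin{proof}
For i, we may conjugate and scale so that $Y=\mathsf R$. If $M=\left(\begin{smallmatrix}a&b\\c&d\end{smallmatrix}\right)$, then
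\[
(\Tr M\mathsf R)^2=(c-b)^2=4-(\Tr M)^2+(b+c)^2+(a-d)^2,
\]
which gives both claims. For ii, diagonalize $M$ and take $Y=\mathsf R$. For iii, each factor $T$ satisfies $Q(T^{-1}T')=e_1e_1^T$. By \eqref{eq:prod}, $Q(M^{-1}M')$ is a sum of positive semidefinite matrices. Two of them are $e_1e_1^T$ and $(T^Te_1)(T^Te_1)^T$, where $T$ is the rightmost factor. The vectors $e_1$ and $T^Te_1$ are independent, so the sum is positive definite.
\end{proof}

\section{The models and the main results}

We write $\hdim$ and $\bdim$ for the Hausdorff and box-counting dimensions. The local dimensions $\lhdim(K,x)$ and $\lbdim(K,x)$ are the limits, as $\epsilon\to0$, of the Hausdorff and upper box-counting dimensions of the part of $K$ within distance $\epsilon$ of $x$. In the terminology of \cite{Y}, a \emph{moderate um-set} is a Cantor set $K$ of measure zero such that $\lhdim(K,\cdot)$ is continuous and nowhere locally constant on $K$, and $\bdim K=\hdim K\in(0,1)$. If the common dimension is one instead, $K$ is a \emph{full} moderate um-set.

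\subsection{Sturmian Hamiltonians}

Let $\Sigma_{\alpha,\lambda}$ be the spectrum of the operator
\[
(H_{\alpha,\lambda}\psi)_j=\psi_{j+1}+\psi_{j-1}+\lambda\chi_{[1-\alpha,1)}(j\alpha\bmod1)\,\psi_j
\]
on $\ell^2(\Z)$, and set $D(\lambda)=\hdim\Sigma_{1/\phi,\lambda}$. It is known that $D:[0,\infty)\to(0,1]$ is continuous, that it is analytic on $(0,\infty)$, and that
\begin{equation}\label{eq:Dknown}
D(0)=1,\qquad 1-D(\lambda)\asymp\lambda\ \text{ as }\lambda\downarrow0,\qquad \lim_{\lambda\to\infty}D(\lambda)=0 .
\end{equation}
These results of \cite{Can,Pol,DG11,DEGT} are collected in \cite[Theorem 6.5]{DFG}.

For $0<s<1$, the Riesz energy of a measure $\mu$ and the Riesz capacity of a compact set $K\subset\R$ are
\[
\mathcal I_s(\mu)=\iint\frac{d\mu(x)\,d\mu(y)}{|x-y|^s},\qquad \Capa_sK=\sup_\mu\frac1{\mathcal I_s(\mu)},
\]
where the supremum is over probability measures on $K$.

\begin{thm}\label{thm:mono}
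Let $\alpha\in(0,1)$ be irrational and let $0<\lambda_1<\lambda_2$. Then
\[
\Capa_s\Sigma_{\alpha,\lambda_2}\le\Capa_s\Sigma_{\alpha,\lambda_1}\quad\text{for all }s\in(0,1),
\]
and hence $\hdim\Sigma_{\alpha,\lambda_2}\le\hdim\Sigma_{\alpha,\lambda_1}$. Moreover, $D$ is a strictly decreasing homeomorphism of $[0,\infty)$ onto $(0,1]$.
\end{thm}

We do not claim strict monotonicity for general $\alpha$.

\subsection{The quantum Fibonacci chain}

Fix distinct couplings $p(a),p(b)>0$, a field $h>0$ and a sequence $\omega\in\Omega$. The chain has Hamiltonian
\[
-\sum_n p(\omega_n)\sigma_n^{(x)}\sigma_{n+1}^{(x)}-h\sum_n\sigma_n^{(z)}.
\]
As in \cite{Y}, we measure energy in units of $h$ and put $J_n=p(\omega_n)/h$. The Jordan-Wigner transformation leads to the operator
\[
(\mathcal J\psi)_n=J_n\psi_{n-1}+(1+J_n^2)\psi_n+J_{n+1}\psi_{n+1},
\]
and the single-fermion energy spectrum is
\[
B_\infty=\{E\in\R:E^2\in\sigma(\mathcal J)\}.
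\]
This set does not depend on $\omega$, and it is the limit of the spectra of the periodic approximants \cite{Y,Y13}. Put
\[
r=\frac{p(a)}{p(b)},\qquad \kappa=\Big|r-\frac1r\Big|,\qquad h_c=p(a)^{1/\phi}p(b)^{1/\phi^2},\qquad E_0(h)=\min_{E\in B_\infty}|E|.
\]
The number $h_c$ is the usual critical field \cite{Pf}.

\begin{thm}\label{thm:quantum}
For all distinct $p(a),p(b)>0$ and all $h>0$, the following hold.
\begin{enumerate}[i.]
\item For every $E\in B_\infty$,
\[
\lhdim(B_\infty,E)=\lbdim(B_\infty,E)=D(\kappa|E|).
\]
This is a strictly decreasing function of $|E|$.
\item The box-counting dimension of $B_\infty$ exists, and
\[
\bdim B_\infty=\hdim B_\infty=D(\kappa E_0(h)).
\]
The set $B_\infty$ is a moderate um-set if $h\ne h_c$, and a full moderate um-set if $h=h_c$.
\item As a function of $h$, $\hdim B_\infty$ increases strictly from $0$ to $1$ on $(0,h_c]$ and decreases strictly from $1$ to $D(\kappa)$ on $[h_c,\infty)$. As $h\to h_c$, we have $1-\hdim B_\infty\asymp|h-h_c|$.
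\end{enumerate}
\end{thm}

\begin{rem}
Statement ii proves the conjecture in \cite[Remark 3.6]{Y} off the critical line. It also corrects \cite[Theorem 3.5]{Y} on that line, where the dimension is asserted to be less than one: the initial condition at $E=0$ does not escape when $h=h_c$. That Fibonacci Jacobi operators can have spectrum of full dimension was observed in \cite{Y13}.
\end{rem}

\subsection{The classical Fibonacci chain}

Fix distinct $p(a),p(b)>0$ and a temperature $\tau>0$, and put $K_c=p(c)/k_B\tau$ for $c\in\{a,b\}$. Let the reduced magnetic field be $i\theta$, with fugacity $e^{i\theta}$. The partition function of the periodic chain with couplings given by $\mathbf f_n$ is the trace of the corresponding product of the matrices
\begin{equation}\label{eq:ising}
\begin{pmatrix}e^{K_c+i\theta}&e^{-K_c-i\theta}\\e^{-K_c+i\theta}&e^{K_c-i\theta}\end{pmatrix},\qquad c\in\{a,b\}.
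\end{equation}
Divide each matrix by $\sqrt{2\sinh 2K_c}$, and let $x_n(\theta)$ be half the trace of the normalized product. The \emph{Lee-Yang set} is
\[
\mathcal Z=\{e^{i\theta}:\theta\in\R,\ \sup_n|x_n(\theta)|<\infty\}.
\]
See \cite{Y,DMY2} for its identification with the thermodynamic limit of the zeros. Let $\theta_0$ be the smallest $\theta\ge0$ with $e^{i\theta}\in\mathcal Z$, and put
\[
\kappa_\tau=\left|\sqrt{\frac{\tanh K_a}{\tanh K_b}}-\sqrt{\frac{\tanh K_b}{\tanh K_a}}\right|.
\]

\begin{thm}\label{thm:classical}
For all distinct $p(a),p(b)>0$ and all $\tau>0$, the following hold.
\begin{enumerate}[i.]
\item For every $e^{i\theta}\in\mathcal Z$, both local dimensions of $\mathcal Z$ at $e^{i\theta}$ equal $D(\kappa_\tau|\sin\theta|)$. This is a strictly decreasing function of $|\sin\theta|$.
\item The set $\mathcal Z$ is a moderate um-set, and $\bdim\mathcal Z=\hdim\mathcal Z=D(\kappa_\tau\sin\theta_0)$.
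\item The dimension of $\mathcal Z$ is a strictly decreasing function of $\tau$.
\end{enumerate}
\end{thm}

\section{Proofs of the theorems}

\subsection{Background on the Fibonacci trace map}\label{ss:trace}

Let
\[
f(x,y,z)=(2xy-z,x,y),\qquad I(x,y,z)=x^2+y^2+z^2-2xyz-1.
\]
Then $I\circ f=I$, so $f$ preserves the surfaces $S_V=\{I=V\}\subset\R^3$. Given $A,B\in\SL$, define
\[
M_0=B,\qquad M_1=A,\qquad M_{n+1}=M_{n-1}M_n .
\]
Put $x_n=\frac12\Tr M_n$ and $x_{-1}=\frac12\Tr AB^{-1}$. The initial condition $\gamma=(x_1,x_0,x_{-1})$ satisfies $f^n(\gamma)=(x_{n+1},x_n,x_{n-1})$.

If a forward orbit is unbounded, then $|x_n|\to\infty$ \cite{Rob}. For some $n$ we then have
\begin{equation}\label{eq:escape}
|x_n|>1,\qquad|x_{n+1}|>1,\qquad|x_nx_{n+1}|>|x_{n-1}| .
\end{equation}
This open condition persists for all larger $n$ and forces escape.

We quote two further results.

\begin{thm}[{\cite{Cas,DG09,Can}; \cite{Y14}, \cite[Section 2]{DMY}}]\label{thm:hyp}
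For $V>0$, the points of $S_V$ with bounded full orbit form a compact, locally maximal, transitive hyperbolic set $\Lambda_V$. The points of $S_V$ with bounded forward orbit form its stable set. As $V$ varies, the stable manifolds make up an $f$-invariant family of smooth surfaces, the center-stable manifolds, which meet each $S_V$ transversally. The local center-stable manifold of a point of $\Lambda_V$ depends continuously on that point in the $C^1$ topology.
\end{thm}

\begin{thm}[{\cite[Sections 3.2, 3.3]{Y13}, \cite[Section 2]{DMY}}]\label{thm:local}
Let $\gamma$ be an analytic curve in $\R^3$, defined on an open interval, and let $\Gamma$ be the set of $t$ for which $\gamma(t)$ has bounded forward orbit. Suppose that $t_0\in\Gamma$, that $V=I(\gamma(t_0))>0$, and that $\gamma'(t_0)$ is not tangent to the center-stable manifold through $\gamma(t_0)$. Then
\[
\lhdim(\Gamma,t_0)=\lbdim(\Gamma,t_0)=\tfrac12\hdim\Lambda_V .
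\]
\end{thm}

The line of initial conditions of the Fibonacci Hamiltonian lies in $S_{\lambda^2/4}$ and is transversal to the stable manifolds \cite{DGY}. Hence
\begin{equation}\label{eq:DV}
\tfrac12\hdim\Lambda_V=D(2\sqrt V).
\end{equation}

The next proposition verifies the last hypothesis of Theorem \ref{thm:local} for both chains.

\begin{prop}\label{prop:trans}
Let $A(t),B(t)\in\SL$ be analytic in $t$, and put $Y_n=M_n^{-1}M_n'$. Suppose that $Y_2(t_0),Y_3(t_0)\in\mathcal C$, that $\gamma(t_0)$ has bounded forward orbit, and that $V=I(\gamma(t_0))>0$. Then $\gamma'(t_0)$ is not tangent to the center-stable manifold through $\gamma(t_0)$.
\end{prop}

\begin{proof}
All quantities are evaluated at $t_0$. By \eqref{eq:prod}, $Y_{n+1}=M_n^{-1}Y_{n-1}M_n+Y_n$. So $Y_n\in\mathcal C$ for $n\geq2$, and by \eqref{eq:mink} the numbers $y_n=\sqrt{\det Y_n}$ satisfy $y_{n+1}\ge y_n+y_{n-1}$ for $n\ge3$. In particular $y_n\to\infty$. Since $2x_n'=\Tr M_nY_n$, Lemma \ref{lem:cone}-i gives
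\begin{equation}\label{eq:speed}
|x_n'|\ge y_n\sqrt{1-x_n^2}\qquad\text{whenever }|x_n|\le1 .
\end{equation}

We claim that
\begin{equation}\label{eq:liminf}
\liminf_{n\to\infty}|x_n|<1 .
\end{equation}
By the recursion and the invariance of $I$, the numbers $x_{n+1}$ and $x_{n-2}$ are
\[
x_nx_{n-1}\pm\sqrt{V+(x_n^2-1)(x_{n-1}^2-1)}.
\]
Hence
\[
\max\{|x_{n+1}|,|x_{n-2}|\}=|x_nx_{n-1}|+\sqrt{V+(x_n^2-1)(x_{n-1}^2-1)} .
\]
Suppose that \eqref{eq:liminf} fails, and let $\ell=\limsup|x_n|<\infty$. Passing to a subsequence with $|x_n|\to\ell$, we get $\ell\ge\ell+\sqrt V$, which is impossible. This proves \eqref{eq:liminf}. Together with \eqref{eq:speed}, it shows that the sequence $Df^n\gamma'=(x_{n+1}',x_n',x_{n-1}')$ is unbounded.

It remains to check that a vector $\xi$ tangent to the center-stable manifold has bounded iterates. For large $n$, the point $f^n(\gamma)$ lies in the local stable manifold of a point of $\Lambda_V$. By Theorem \ref{thm:hyp} and compactness, the center-stable tangent planes along the orbit are uniformly transversal to $S_V$. So the plane at $f^n(\gamma)$ has a basis $e_n,g_n$, where $e_n$ is a unit stable vector, $dI(g_n)=1$, and $\sup_n\|g_n\|<\infty$. Invariance of $I$ gives
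\[
Df^n\xi=\beta_ne_n+dI(\xi)g_n,\qquad Df\,g_n-g_{n+1}=O(1)\,e_{n+1}.
\]
Stable vectors are contracted at a uniform exponential rate, so $\beta_n$ is bounded by a convergent geometric series.
\end{proof}

\subsection{Proof of Theorem \ref{thm:mono}}

Fix $\alpha$, and let $m_k$ be as in Section \ref{ss:words}. For $A,B\in\SL$, define
\[
P_{-1}=A,\qquad P_0=B,\qquad P_{k+1}=P_{k-1}P_k^{\,m_{k+1}} .
\]
Since $P_{k-1}=P_{k+1}P_k^{-m_{k+1}}$, the map $(A,B)\mapsto(P_n,P_{n-1})$ is a diffeomorphism of $\SL^2$, and $A,B$ are words in $P_n^{\pm1},P_{n-1}^{\pm1}$. For the choice
\begin{equation}\label{eq:AB}
A=T_{1,\lambda}(E),\qquad B=T_{1,0}(E),
\end{equation}
the trace $\Delta_n(E,\lambda)=\Tr P_n$ is the discriminant of the periodic operator with period word $\mathbf s_n$.

We use the following facts from Floquet theory \cite[Chapter 7]{Tes}. For $\lambda\ge0$, the polynomial $\Delta_n(\cdot,\lambda)$ is monic of degree $q_n$. Its zeros are simple and lie in $[-2,2+\lambda]$. Its critical points $c_1(\lambda)<\dots<c_{q_n-1}(\lambda)$ are therefore real and simple, and they depend smoothly on $\lambda$. Finally, $|\Delta_n(c_j,\lambda)|\ge2$, with equality when $\lambda=0$.

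Until Section \ref{sss:limit}, we fix $n\ge2$ and write $\Delta=\Delta_n$.

\subsubsection{Critical values of the discriminant}

\begin{lem}\label{lem:nocrit}
If $E\in\R$, $\lambda>0$ and $|\Delta(E,\lambda)|>2$, then $\partial_E\Delta$ and $\partial_\lambda\Delta$ do not both vanish at $(E,\lambda)$.
\end{lem}

\begin{proof}
We first work with arbitrary $(A,B)\in\SL^2$. For $-1\le k\le n$, put $U_k=P_k^{(-1)^{n-k}}$. The recursion gives
\[
U_{k-1}=\begin{cases}U_{k+1}U_k^{\,m_{k+1}},&n-k\text{ odd},\\ U_k^{\,m_{k+1}}U_{k+1},&n-k\text{ even}.\end{cases}
\]
By downward induction, each $U_k$ is a product of copies of $P_n$ and $P_{n-1}^{-1}$, and $P_n$ occurs in it whenever $n-k$ is even. Thus $N=U_{-1}U_0$ is such a product, with at least one factor $P_n$. Moreover, $N$ equals $AB^{-1}$ or $A^{-1}B$, so $\Tr N=\Tr AB^{-1}$.

By the Fricke trace identities, there is a polynomial $\Pi$ such that
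\[
\Tr P_n=\Pi(\Tr A,\Tr B,\Tr N)\qquad\text{on }\SL^2 .
\]
For the matrices \eqref{eq:AB} we have $AB^{-1}=\left(\begin{smallmatrix}1&-\lambda\\0&1\end{smallmatrix}\right)$. Hence $\Tr N=2$, $N\ne\pm\mathbb I$, and
\[
\Delta(E,\lambda)=\Pi(E-\lambda,E,2).
\]
Suppose that both derivatives of $\Delta$ vanish. Then so do the first two partial derivatives of $\Pi$ at $(E-\lambda,E,2)$. At the point \eqref{eq:AB} of $\SL^2$, we therefore have
\begin{equation}\label{eq:dep}
d(\Tr P_n)=c\;d(\Tr N)\qquad\text{for some }c\in\R .
\end{equation}

Now use $(P_n,P_{n-1})$ as coordinates. By Lemma \ref{lem:cone}-ii, there is $Y\in\mathcal C$ with $\Tr P_nY=0$. Replace $P_n$ by $P_ne^{\epsilon Y}$, keep $P_{n-1}$ fixed, and differentiate at $\epsilon=0$. The derivative of $\Tr P_n$ is zero. By \eqref{eq:prod}, $N^{-1}N'$ is a nonempty sum of conjugates of $Y$, so it lies in $\mathcal C$. By Lemma \ref{lem:cone}-i, the derivative of $\Tr N$ is nonzero.

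It follows that $c=0$ in \eqref{eq:dep}. Then $\Tr P_nX=0$ for every traceless $X$, so $P_n=\pm\mathbb I$. This contradicts $|\Delta|>2$.
\end{proof}

\begin{lem}\label{lem:loewner}
For $\lambda>0$, there are smooth functions $\beta(\lambda)\in\R$ and $\varrho_j(\lambda)>0$ such that
\begin{equation}\label{eq:v}
v(z,\lambda):=-\frac{\partial_\lambda\Delta(z,\lambda)}{\partial_E\Delta(z,\lambda)}=\beta(\lambda)+\sum_{j=1}^{q_n-1}\frac{\varrho_j(\lambda)}{z-c_j(\lambda)} .
\end{equation}
\end{lem}

\begin{proof}
Let $d_j(\lambda)=|\Delta(c_j(\lambda),\lambda)|$. We first show that $d_j(\lambda)>2$ for $\lambda>0$; this is the known fact that the gaps of the approximants are open (see \cite{BBL}). If $d_j(\lambda)=2$, then Lemma \ref{lem:cone}-i and iii give $P_n=\pm\mathbb I$ at $E=c_j$. Then $P_n$ and $P_{n-1}$ commute, and hence so do $A$ and $B$. This is false for \eqref{eq:AB} when $\lambda\ne0$.

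Since $\partial_E\Delta$ vanishes at $c_j$, we have
\[
d_j'(\lambda)=\operatorname{sgn}\Delta(c_j,\lambda)\cdot\partial_\lambda\Delta(c_j,\lambda).
\]
By Lemma \ref{lem:nocrit}, $d_j'$ has no zeros on $(0,\infty)$. Since $d_j(0)=2<d_j(\lambda)$, it is positive there. So $\partial_\lambda\Delta$ and $\Delta$ have the same sign at $c_j$.

On the other hand, $\partial_E\Delta/\Delta$ has negative derivative between the zeros of $\Delta$, because these zeros are all real. So $\partial_E^2\Delta$ and $\Delta$ have opposite signs at $c_j$. The residue of $v$ at $c_j$ is therefore
\[
\varrho_j=-\frac{\partial_\lambda\Delta(c_j,\lambda)}{\partial_E^2\Delta(c_j,\lambda)}>0 .
\]
Finally, $\partial_\lambda\Delta$ has degree at most $q_n-1$ in $E$, so the polynomial part of $v$ is a real constant.
\end{proof}

\subsubsection{Riesz energies along the Loewner flow}

Let $\C_+$ be the open upper half-plane. For $z\in\C_+$, solve
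\[
\frac{dz_\lambda}{d\lambda}=v(z_\lambda,\lambda),\qquad z_{\lambda_2}=z,
\]
in the direction of decreasing $\lambda$. By \eqref{eq:v}, $\operatorname{Im}z_\lambda$ increases as $\lambda$ decreases. By the definition of $v$, the value $\Delta(z_\lambda,\lambda)$ is constant, so $z_\lambda$ stays bounded. The solution therefore exists on $[\lambda_1,\lambda_2]$. The continuous map $\Phi_n(z)=z_{\lambda_1}$ satisfies
\begin{equation}\label{eq:Phi}
\Delta_n(\Phi_n(z),\lambda_1)=\Delta_n(z,\lambda_2),\qquad \operatorname{Im}\Phi_n(z)\ge\operatorname{Im}z .
\end{equation}

Fix $s\in(0,1)$. For $z,w\in\C_+$, define, using the principal branch,
\begin{equation}\label{eq:kernel}
k(z,w)=\big(-i(z-\bar w)\big)^{-s}=\frac1{\Gamma(s)}\int_0^\infty t^{s-1}e^{itz}\,\overline{e^{itw}}\,dt .
\end{equation}
For a compactly supported probability measure $\nu$ on $\C_+$, let $\mathcal E(\nu)=\iint k\,d\nu\,d\nu$. This number is real. Since $-i(z-\bar w)$ has positive real part,
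\begin{equation}\label{eq:lower}
\mathcal E(\nu)\ge\cos\frac{\pi s}2\iint\frac{d\nu(z)\,d\nu(w)}{|z-\bar w|^{s}} .
\end{equation}

\begin{lem}\label{lem:energy}
For every such $\nu$, we have $\mathcal E((\Phi_n)_*\nu)\le\mathcal E(\nu)$.
\end{lem}

\begin{proof}
By \eqref{eq:v},
\[
\frac{d}{d\lambda}k(z_\lambda,w_\lambda)
=-s\,k(z_\lambda,w_\lambda)\frac{v(z_\lambda,\lambda)-v(\bar w_\lambda,\lambda)}{z_\lambda-\bar w_\lambda}
=s\sum_j\frac{\varrho_j\,k(z_\lambda,w_\lambda)}{(z_\lambda-c_j)(\bar w_\lambda-c_j)} .
\]
Let $\nu_\lambda$ be the image of $\nu$ under $z\mapsto z_\lambda$. Integrating this identity and using \eqref{eq:kernel}, we obtain
\[
\frac{d}{d\lambda}\mathcal E(\nu_\lambda)=\frac{s}{\Gamma(s)}\sum_j\varrho_j\int_0^\infty t^{s-1}\left|\int\frac{e^{itz}}{z-c_j}\,d\nu_\lambda(z)\right|^2dt\ge0 .
\]
The interchanges are justified because the supports stay in a compact subset of $\C_+$. Hence $\mathcal E(\nu_{\lambda_1})\le\mathcal E(\nu_{\lambda_2})$.
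\end{proof}

\subsubsection{Passage to the limit}\label{sss:limit}

Let $dN_\lambda$ be the density of states measure of $H_{\alpha,\lambda}$, which is supported on $\Sigma_{\alpha,\lambda}$. By the Thouless formula \cite[Chapter 5]{Tes}, the Lyapunov exponent is
\[
L_\lambda(z)=\int\log|z-t|\,dN_\lambda(t)\ge0,\qquad z\in\C .
\]
It vanishes on $\Sigma_{\alpha,\lambda}$ \cite{BIST}. Being nonnegative and upper semicontinuous, it is continuous at every point of $\Sigma_{\alpha,\lambda}$. Off the spectrum it is harmonic, and positive by the minimum principle. Thus $L_\lambda$ is continuous on $\C$, and its zero set is $\Sigma_{\alpha,\lambda}$.

The zeros of $\Delta_n(\cdot,\lambda)$ are the eigenvalues of the restriction of $H_{\alpha,\lambda}$ to $[1,q_n]$ with Floquet phase $\pi/2$. This matrix differs from the Dirichlet restriction by a matrix of rank at most two. So the normalized counting measures of the zeros converge weakly to $dN_\lambda$, and
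\begin{equation}\label{eq:conv}
\frac1{q_n}\log|\Delta_n(z,\lambda)|\longrightarrow L_\lambda(z)\qquad\text{locally uniformly on }\C_+ .
\end{equation}

Let $\mu$ be a probability measure on $\Sigma_{\alpha,\lambda_2}$ with $\mathcal I_s(\mu)<\infty$. For $0<\epsilon<1$, let $\mu_\epsilon$ be its translate by $i\epsilon$. By dominated convergence,
\begin{equation}\label{eq:mueps}
\mathcal E(\mu_\epsilon)=\iint\operatorname{Re}\big(2\epsilon-i(x-y)\big)^{-s}d\mu(x)\,d\mu(y)\xrightarrow[\epsilon\to0]{}\cos\frac{\pi s}2\;\mathcal I_s(\mu).
\end{equation}

On the support of $\mu_\epsilon$ we have $|\Delta_n(z,\lambda_2)|\le(\lambda_2+5)^{q_n}$. By \eqref{eq:Phi}, the measure $(\Phi_n)_*\mu_\epsilon$ is therefore supported in the compact set
\[
\{z:\ \operatorname{Im}z\ge\epsilon,\ \operatorname{dist}(z,[-2,2+\lambda_2])\le\lambda_2+5\},
\]
which does not depend on $n$. By \eqref{eq:Phi} and \eqref{eq:conv}, we can choose $n=n(\epsilon)$ so large that, on the support of $\nu^\epsilon:=(\Phi_n)_*\mu_\epsilon$,
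\[
L_{\lambda_1}\le\epsilon+\max_{x\in\Sigma_{\alpha,\lambda_2}}L_{\lambda_2}(x+i\epsilon).
\]
The right side tends to zero with $\epsilon$, and the supports are uniformly bounded. Hence, along a sequence $\epsilon\to0$, the measures $\nu^\epsilon$ converge weakly to a probability measure $\nu$ on $\{L_{\lambda_1}=0\}=\Sigma_{\alpha,\lambda_1}$.

The kernel $|z-\bar w|^{-s}$ is nonnegative and lower semicontinuous. By \eqref{eq:lower}, Lemma \ref{lem:energy} and \eqref{eq:mueps}, along the same sequence,
\[
\mathcal I_s(\nu)\le\liminf\iint\frac{d\nu^\epsilon(z)\,d\nu^\epsilon(w)}{|z-\bar w|^{s}}\le\lim\frac{\mathcal E(\mu_\epsilon)}{\cos(\pi s/2)}=\mathcal I_s(\mu).
\]
This proves the inequality of capacities. The inequality of dimensions follows from Frostman's theorem \cite[Chapter 8]{Mat}: for compact $K\subset\R$, $\hdim K$ is the supremum of $0$ and those $s\in(0,1)$ with $\Capa_sK>0$.

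In particular, $D$ is non-increasing. It is analytic on $(0,\infty)$, and non-constant there by \eqref{eq:Dknown}, so it is constant on no interval. It is therefore strictly decreasing, and its range is given by \eqref{eq:Dknown}. \qed

\subsection{Proof of Theorem \ref{thm:quantum}}

Put $J_a=p(a)/h$ and $J_b=p(b)/h$. The transfer matrices of $\mathcal J$ at spectral parameter $t$ are $A=T_{J_a,1+J_a^2}(t)$ and $B=T_{J_b,1+J_b^2}(t)$. The curve of initial conditions is\footnote{In \cite{Y} the first two coordinates appear in the opposite order, which exchanges the names of the letters.}
\[
\gamma(t)=\left(\frac{t-1-J_a^2}{2J_a},\ \frac{t-1-J_b^2}{2J_b},\ \frac{J_a^2+J_b^2}{2J_aJ_b}\right),
\]
and substitution gives $I(\gamma(t))=\kappa^2t/4$. By \cite[Theorem 2.1 and Section 3.1]{Y13}, $\sigma(\mathcal J)$ is a Cantor set of measure zero, and it consists of those $t$ for which $\gamma(t)$ has bounded forward orbit. We also have
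\[
\mathcal J=WW^*,\qquad\text{where }W=1+G/h\text{ and }(G\psi)_n=p(\omega_n)\psi_{n-1}.
\]
So $\sigma(\mathcal J)\subset[0,\infty)$, and $B_\infty$ is a Cantor set of measure zero.

\subsubsection{Local and global dimensions}

Let $E\in B_\infty\setminus\{0\}$. By Lemma \ref{lem:cone}-iii, Proposition \ref{prop:trans} applies at $t_0=E^2$. The map $E\mapsto E^2$ is a local diffeomorphism there, so Theorem \ref{thm:local} and \eqref{eq:DV} show that both local dimensions equal $D(\kappa|E|)$.

If $0\in B_\infty$, then $0$ is a limit of other points of $B_\infty$, and their local dimensions tend to $D(0)=1$. So both local dimensions at $0$ equal one. Together with Theorem \ref{thm:mono}, this proves i.

Hausdorff dimension and upper box-counting dimension are both stable under finite unions. By compactness, each equals the supremum of its local values, which is $D(\kappa E_0)$ by Theorem \ref{thm:mono}. The lower box-counting dimension lies between them. This proves the formula in ii. The local dimension is continuous and at most two-to-one, so it is nowhere locally constant on the perfect set $B_\infty$. The rest of ii follows from \eqref{eq:gap} below, which shows that $E_0=0$ exactly when $h=h_c$.

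\subsubsection{Dependence on the field}

Let $r_*=\max\{r,1/r\}$. By the count of letters in Section \ref{ss:words}, a product of $k$ consecutive couplings $p(\omega_n)$ is within a factor $r_*$ of $h_c^k$. Conjugation by $\psi_n\mapsto(-1)^n\psi_n$ takes $W$ to $1-G/h$. For $h\neq h_c$, the inverse of $1-G/h$ is therefore $\pm X_h$, where
\[
X_h=\sum_{k\ge0}(G/h)^k\quad\text{if }h>h_c,\qquad X_h=\sum_{k\ge1}(G/h)^{-k}\quad\text{if }h<h_c .
\]
Thus $E_0(h)=\|X_h\|^{-1}$.

The matrix entries of $X_h$ are nonnegative. They are within a factor $r_*$ of the entries of the convolution operator obtained by replacing every coupling with $h_c$, and that operator has norm $|1-h_c/h|^{-1}$. Hence
\begin{equation}\label{eq:gap}
r_*^{-1}\,|1-h_c/h|\le E_0(h)\le r_*\,|1-h_c/h| .
\end{equation}
Since $W$ is norm continuous in $h$, the function $E_0$ is continuous, and \eqref{eq:gap} also holds at $h=h_c$.

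If $h<h'<h_c$, then $X_{h'}\ge(h'/h)X_h$ entrywise, so $\|X_{h'}\|>\|X_h\|$.

If $h_c<h'<h$, put $\delta=1/h'-1/h>0$. The resolvent identity gives
\[
X_{h'}=X_h+\delta X_{h'}GX_h\ge(1+\delta G)X_h\qquad\text{entrywise}.
\]
For nonnegative $\psi$, it follows that
\[
\|X_{h'}\psi\|^2\ge\big(1+\delta^2\min\{p(a),p(b)\}^2\big)\|X_h\psi\|^2 .
\]
The norm of $X_h$ can be computed on nonnegative vectors, so again $\|X_{h'}\|>\|X_h\|$.

Thus $E_0$ decreases strictly on $(0,h_c]$ and increases strictly on $[h_c,\infty)$. It tends to infinity as $h\to0$, by \eqref{eq:gap}. It tends to one as $h\to\infty$, because $W\to1$. Statement iii now follows from ii, Theorem \ref{thm:mono}, \eqref{eq:Dknown} and \eqref{eq:gap}. \qed

\subsection{Proof of Theorem \ref{thm:classical}}

For $c\in\{a,b\}$, define $u_c>0$ by $e^{2u_c}=\coth K_c$. The normalized matrix \eqref{eq:ising} equals $e^{u_c\sigma^{(x)}}e^{i\theta\sigma^{(z)}}$. A fixed unitary conjugation permutes the Pauli matrices cyclically, taking $\sigma^{(x)}$ to $\sigma^{(z)}$ and $i\sigma^{(z)}$ to $\mathsf R$. So we may use the real matrices
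\[
A(\theta)=e^{u_a\sigma^{(z)}}e^{\theta\mathsf R},\qquad B(\theta)=e^{u_b\sigma^{(z)}}e^{\theta\mathsf R}.
\]
They satisfy $A^{-1}A'=B^{-1}B'=\mathsf R$. By \eqref{eq:mink} and \eqref{eq:prod}, $Y_n\in\mathcal C$ and $y_n\ge F_n$ for all $n$ and $\theta$. The initial condition and the invariant are
\[
\gamma(\theta)=\big(\cosh u_a\cos\theta,\ \cosh u_b\cos\theta,\ \cosh(u_a-u_b)\big),
\]
\[
I(\gamma(\theta))=\sinh^2(u_a-u_b)\sin^2\theta=\tfrac14\kappa_\tau^2\sin^2\theta .
\]

For $\theta\in\pi\Z$ and $n\geq2$, we have $|x_n|=\cosh(F_{n-1}u_a+F_{n-2}u_b)$, which is unbounded. The point $\gamma(\pi/2)$ is periodic. The set $\mathcal Z$ is closed by \eqref{eq:escape}, and it is invariant under $\theta\mapsto-\theta$ and $\theta\mapsto\pi-\theta$. Hence $0<\theta_0\le\pi/2$, and the minimum of $|\sin\theta|$ on $\mathcal Z$ is $\sin\theta_0>0$.

Proposition \ref{prop:trans} therefore applies at every point of $\mathcal Z$. Statement i follows from Theorem \ref{thm:local}, \eqref{eq:DV} and Theorem \ref{thm:mono}. The formula in ii follows by compactness, as in the quantum case. All local dimensions lie in $(0,1)$, so $\mathcal Z$ has no isolated points and has measure zero. The local dimension is continuous and at most four-to-one. This proves ii.

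For iii, let $\theta^{(n)}$ be the smallest positive zero of $x_n$. We claim that
\begin{equation}\label{eq:edge}
\theta_0=\liminf_{n\to\infty}\theta^{(n)} .
\end{equation}
Let $\epsilon>0$. By \eqref{eq:escape} and compactness, $x_n$ has no zeros in $[0,\theta_0-\epsilon]$ for large $n$. Conversely, by \eqref{eq:liminf}, we have $|x_n(\theta_0)|<1$ for infinitely many $n$. By \eqref{eq:speed}, $|(\arccos x_n)'|\ge F_n$ wherever $|x_n|<1$. So for these $n$, the function $x_n$ has a zero within $\pi/(2F_n)$ of $\theta_0$. This proves \eqref{eq:edge}.

Camia, Jiang and Newman \cite{CJN} proved the following for every finite Ising model with ferromagnetic pair interactions: the modulus of the zero of the partition function closest to the origin, in the field variable, is non-increasing in each interaction. By the Lee-Yang theorem, this modulus is $\theta^{(n)}$ for our chain. So $\theta^{(n)}$ is non-decreasing in $\tau$, and by \eqref{eq:edge} so is $\theta_0$.

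Finally, suppose without loss of generality that $p(a)<p(b)$. Then $\tanh K_b/\tanh K_a>1$, and
\[
\tau\frac{d}{d\tau}\log\frac{\tanh K_b}{\tanh K_a}=\frac{2K_a}{\sinh2K_a}-\frac{2K_b}{\sinh2K_b}>0 .
\]
So $\kappa_\tau\sin\theta_0$ is strictly increasing in $\tau$, and iii follows from Theorem \ref{thm:mono}. \qed

\begin{thebibliography}{99}

\bibitem{BBL} R. Band, S. Beckus, R. Loewy, \emph{The dry ten Martini problem for Sturmian Hamiltonians}, arXiv:2402.16703.

\bibitem{BIST} J. Bellissard, B. Iochum, E. Scoppola, D. Testard, \emph{Spectral properties of one dimensional quasi-crystals}, Comm. Math. Phys. 125 (1989).

\bibitem{CJN} F. Camia, J. Jiang, C. M. Newman, \emph{Monotonicity of Ursell functions in the Ising model}, Comm. Math. Phys. 401 (2023).

\bibitem{Can} S. Cantat, \emph{Bers and H\'enon, Painlev\'e and Schr\"odinger}, Duke Math. J. 149 (2009).

\bibitem{Cas} M. Casdagli, \emph{Symbolic dynamics for the renormalization map of a quasiperiodic Schr\"odinger equation}, Comm. Math. Phys. 107 (1986).

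\bibitem{DEFGM} D. Damanik, M. Embree, J. Fillman, A. Gorodetski, M. Mei, \emph{Continuum Fibonacci Schr\"odinger operators in the strongly coupled regime}, arXiv:2603.24462.

\bibitem{DEG} D. Damanik, M. Embree, A. Gorodetski, \emph{Spectral properties of Schr\"odinger operators arising in the study of quasicrystals}, in Mathematics of Aperiodic Order, Birkh\"auser, 2015; arXiv:1210.5753.

\bibitem{DEGT} D. Damanik, M. Embree, A. Gorodetski, S. Tcheremchantsev, \emph{The fractal dimension of the spectrum of the Fibonacci Hamiltonian}, Comm. Math. Phys. 280 (2008).

\bibitem{DFG} D. Damanik, J. Fillman, A. Gorodetski, \emph{Continuum Schr\"odinger operators associated with aperiodic subshifts}, Ann. Henri Poincar\'e 15 (2014).

\bibitem{DG09} D. Damanik, A. Gorodetski, \emph{Hyperbolicity of the trace map for the weakly coupled Fibonacci Hamiltonian}, Nonlinearity 22 (2009).

\bibitem{DG11} D. Damanik, A. Gorodetski, \emph{Spectral and quantum dynamical properties of the weakly coupled Fibonacci Hamiltonian}, Comm. Math. Phys. 305 (2011).

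\bibitem{DGY} D. Damanik, A. Gorodetski, W. Yessen, \emph{The Fibonacci Hamiltonian}, Invent. Math. 206 (2016).

\bibitem{DMY} D. Damanik, P. Munger, W. Yessen, \emph{Orthogonal polynomials on the unit circle with Fibonacci Verblunsky coefficients, I. The essential support of the measure}, J. Approx. Theory 173 (2013).

\bibitem{DMY2} D. Damanik, P. Munger, W. Yessen, \emph{Orthogonal polynomials on the unit circle with Fibonacci Verblunsky coefficients, II. Applications}, J. Stat. Phys. 153 (2013).

\bibitem{DS} P. Deift, B. Simon, \emph{Almost periodic Schr\"odinger operators, III}, Comm. Math. Phys. 90 (1983).

\bibitem{Ham} D. H. Hamilton, \emph{Conformal distortion of boundary sets}, Trans. Amer. Math. Soc. 308 (1988).

\bibitem{Lot} M. Lothaire, \emph{Algebraic Combinatorics on Words}, Cambridge University Press, 2002.

\bibitem{MO} V. A. Marchenko, I. V. Ostrovskii, \emph{A characterization of the spectrum of the Hill operator}, Mat. Sb. 97 (1975).

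\bibitem{Mat} P. Mattila, \emph{Geometry of Sets and Measures in Euclidean Spaces}, Cambridge University Press, 1995.

\bibitem{MY} M. Mei, W. Yessen, \emph{Tridiagonal substitution Hamiltonians}, Math. Model. Nat. Phenom. 9 (2014).

\bibitem{Pf} P. Pfeuty, \emph{An exact result for the 1D random Ising model in a transverse field}, Phys. Lett. A 72 (1979).

\bibitem{Pol} M. Pollicott, \emph{Analyticity of dimensions for hyperbolic surface diffeomorphisms}, Proc. Amer. Math. Soc. 143 (2015).

\bibitem{Rob} J. A. G. Roberts, \emph{Escaping orbits in trace maps}, Physica A 228 (1996).

\bibitem{Tes} G. Teschl, \emph{Jacobi Operators and Completely Integrable Nonlinear Lattices}, Amer. Math. Soc., 2000.

\bibitem{Y13} W. N. Yessen, \emph{Spectral analysis of tridiagonal Fibonacci Hamiltonians}, J. Spectr. Theory 3 (2013); arXiv:1111.0953.

\bibitem{Y14} W. N. Yessen, \emph{On the spectrum of 1D quantum Ising quasicrystal}, arXiv:1110.6894.

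\bibitem{Y} W. N. Yessen, \emph{Properties of 1D classical and quantum Ising models: rigorous results}, arXiv:1203.2221.

\end{thebibliography}

\end{document}
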